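\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tH}{\tilde H}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\begin{document}
\title[Analyticity in the obstacle problem for stable operators]{Analyticity of the regular free boundary in the obstacle problem for stable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

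\begin{abstract}
We consider the obstacle problem for stable integro-differential operators, which may be non-symmetric and may carry a critical or subcritical drift. We prove that the regular free boundary is real analytic if the kernel and the obstacle are real analytic, and smooth if they are smooth. For even kernels comparable to that of the fractional Laplacian we also prove a converse: if the kernel is not analytic (not smooth), then the regular free boundary can fail to be analytic (smooth) in a region where the obstacle is a quadratic polynomial. The main tool is a boundary Harnack principle in which the boundary quotient depends holomorphically on the operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this article is the higher regularity of the free boundary in obstacle problems driven by stable L\'evy processes. For $n\ge2$ and $s\in(0,1)$ we work with the operators
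\begin{equation}\label{eq:L}
Lw(x)=\int_{\R^n}\big(w(x)-w(x+y)+\chi_s(y)\,y\cdot\nabla w(x)\big)K(y)\,dy+b\cdot\nabla w(x).
\end{equation}
Here $\chi_s=0$ for $s<\frac12$, $\chi_s=\mathbf 1_{B_1}$ for $s=\frac12$, and $\chi_s=1$ for $s>\frac12$. We always assume the following.
\begin{itemize}
\item[(K1)] $K\ge0$ is homogeneous of degree $-n-2s$. It is bounded on $\Sp$, and there is no hemisphere on which it vanishes almost everywhere.
\item[(K2)] $b\in\R^n$ is constant. If $s<\frac12$ then $b=0$, and if $s=\frac12$ then $\int_{\Sp}yK(y)\,dy=0$.
\end{itemize}
We call $K$ smooth or analytic if it agrees a.e.\ on $\Sp$ with such a function.

Given a bounded \emph{obstacle} $\varphi:\R^n\to\R$, we consider bounded solutions $v$ of
\begin{equation}\label{eq:OP}
\min\{Lv,\,v-\varphi\}=0\quad\text{in }B_1.
\end{equation}
This means that $u:=v-\varphi$ is continuous and non-negative in $B_1$, and that $Lv\ge0$ in the sense of distributions, with equality where $u>0$. Within $B_1$ we have the \emph{contact set} $\Lambda_u:=\{u=0\}$, the \emph{non-coincidence set} $\Omega_u:=\{u>0\}$ and the \emph{free boundary} $\Gamma_u:=\p\Omega_u$.

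The growth of $u$ at $\Gamma_u$ is governed by the part of $L$ which is homogeneous of order $2s$. Write $L=L_0+b_*\cdot\nabla$, where $b_*=b$ for $s>\frac12$ and $b_*=0$ otherwise. Let $A$ be the symbol of $L_0$, so that $L_0e^{i\xi\cdot x}=A(\xi)e^{i\xi\cdot x}$, and put
\[
\gamma(\nu):=s+\tfrac1\pi\arg A(\nu),\qquad\nu\in\Sp .
\]
For symmetric operators $\gamma\equiv s$.

\begin{defi}\label{defi:reg}
A point $x_0\in\Gamma_u$ is \emph{regular} if the following holds.
\begin{itemize}
\item[(i)] Near $x_0$, the function $u$ is $C^1$ and $\Omega_u$ is the region above a $C^1$ graph.
\item[(ii)] There is no $\eps>0$ such that $\fint_{B_r(x_0)}u=O(r^{1+\gamma(\nu)+\eps})$ as $r\to0$. Here $\nu$ is the inner normal of $\Omega_u$ at $x_0$.
\end{itemize}
\end{defi}

This covers the usual regular points. At those, $u=c\,((x-x_0)\cdot\nu)_+^{1+\gamma(\nu)}$ up to higher order with $c>0$, and $\Gamma_u$ is known to be $C^{1,\alpha}$. See \cite{CSS,CRS,RW} for even kernels, \cite{GPPS,FR18} for subcritical and critical drifts, and \cite[Theorem 2.2]{FRS} for non-symmetric kernels.

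\subsection{Main results}
Koch, R\"uland and Shi \cite{KRS} proved that for $L=(-\Delta)^s$ the regular free boundary inherits smoothness and analyticity from the obstacle. Our first theorem extends this to the operators \eqref{eq:L}.

\begin{thm}\label{thm:main}
Let $L$ satisfy \emph{(K1)--(K2)}, let $v$ solve \eqref{eq:OP}, and let $x_0\in\Gamma_u$ be regular.
\begin{itemize}
\item[(i)] If $K$ is analytic and $\varphi$ is analytic near $x_0$, then $\Gamma_u$ is analytic near $x_0$.
\item[(ii)] If $K$ is smooth and $\varphi$ is smooth near $x_0$, then $\Gamma_u$ is smooth near $x_0$.
\end{itemize}
\end{thm}

The $C^{1,\alpha}$ theory needs no regularity of the kernel, so one may ask whether the hypothesis on $K$ can be dropped. Our second theorem shows that, in the class of operators of \cite{CRS}, it cannot be weakened at all.

\begin{thm}\label{thm:converse}
Let $b=0$, and let $K$ be even and bounded from above and below by positive constants on $\Sp$. Suppose that $K$ is not analytic (respectively, not smooth). Then there are $v,\varphi\in C^{1,s}(\R^n)$, both vanishing at infinity, such that
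\[
\min\{Lv,\,v-\varphi\}=0\ \text{ in }\R^n,\qquad\varphi=1-|x|^2\ \text{ in }B_2,
\]
and such that the free boundary in $B_2$ is a compact hypersurface which consists of regular points and is not analytic (respectively, not smooth).
\end{thm}

Thus, in this class, the conclusion of Theorem \ref{thm:main}\,(i) holds for all solutions \emph{if and only if} $K$ is analytic. Likewise, that of Theorem \ref{thm:main}\,(ii) holds if and only if $K$ is smooth.

\begin{rmk}
Theorem \ref{thm:converse} is the converse of a local statement. The obstacle is polynomial in $B_2$, but the solution also touches it far away, where it is less regular. We do not decide whether such examples exist with an obstacle that is analytic (or smooth) in all of $\R^n$. We also do not prove the converse for non-symmetric operators.
\end{rmk}

\subsection{Strategy of the proof}
There are three ingredients.

\emph{A boundary Harnack principle for complex operators.} If $\Gamma_u=\{x_n=g(x')\}$, then $-\nabla g$ is the boundary value of $\nabla'u/\p_nu$. After flattening $\Gamma_u$, numerator and denominator solve a small perturbation of $L_0$ in a half-ball. Using energy estimates only, we show that such a quotient has H\"older boundary values, even when the perturbation is complex. These values then depend holomorphically on the operator (Proposition \ref{prop:BH}). The rate at which the two solutions vanish varies with the operator, but it cancels in the quotient. This is why the variable exponent $\gamma(\nu)$ causes no difficulty.

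\emph{A fixed point equation.} We compose the flattening map with a localized translation by $a\in\R^{n-1}$. The translated graph solves a fixed point equation which is analytic in $a$. After a rescaling $\nabla'u$ is small, so by Cauchy's estimates this equation is a contraction. The implicit function theorem then gives the regularity of $g$. We need no extension problem, no hodograph transform and no higher order Schauder estimates.

\emph{Oscillating perturbations.} If $K$ is not analytic, a distant source creates oscillations of frequency $N$ and size $e^{-o(N)}$ at the contact set. We show by barriers that the free boundary follows these oscillations. This is incompatible with a uniform analytic bound, and Baire's theorem gives Theorem \ref{thm:converse}.

\subsection{Context and literature}
For $s=\frac12$ and $L=\sqrt{-\Delta}$, analyticity of the regular free boundary is due to Koch, Petrosyan and Shi \cite{KPS}, and smoothness was obtained independently by De Silva and Savin \cite{DS}. For all $s$, the fractional Laplacian was treated in \cite{KRS} and, in the smooth case, by Jhaveri and Neumayer \cite{JN}. All these works use the local extension problem.

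Beyond the fractional Laplacian, the closest result is that of Abatangelo and Ros-Oton \cite{AR}. They proved Theorem \ref{thm:main}\,(ii) for even, strictly positive kernels and $b=0$, together with sharp results in H\"older classes, which we do not address. Barrios, Ros-Oton and Weidner \cite{BRW} gave a second proof of smoothness, based on a weighted equation for $\p_iu/\p_nu$. For a subcritical drift, Kukuljan \cite{Kuk} proved smoothness when $s$ is irrational. To our knowledge, analyticity was known only for the fractional Laplacian and its images under linear maps. Even smoothness appears to be new for non-symmetric kernels, for $\sqrt{-\Delta}+b\cdot\nabla$, and for subcritical drifts with rational $s$. We know of no earlier result like Theorem \ref{thm:converse}.

Several ideas are borrowed. The use of the boundary Harnack principle for quotients of derivatives goes back to \cite{AC}. For real nonlocal operators in flat domains, such principles are proved in \cite{RS,GR}, and the exponent $\gamma(\nu)$ appears in \cite{FR18,DRSV}. The half-space analysis is the Wiener--Hopf method \cite{Esk,Gru}. The holomorphic dependence in Proposition \ref{prop:BH} is analogous to Ruelle's theorem on products of positive matrices \cite{Rue}. The localized translations come from \cite{Ang,KL,KRS}. Oscillating exterior data were used by Serra \cite{Ser} to disprove interior estimates for rough kernels.

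\subsection{Organization of the article}
Section \ref{sec:pre} fixes the setting and the function spaces. Section \ref{sec:asymp} contains the boundary Harnack principle. In Section \ref{sec:map} we describe how $L$ depends on a change of variables, and in Section \ref{sec:IFT} we prove Theorem \ref{thm:main}. Section \ref{sec:nec}, which is independent of Sections \ref{sec:pre}--\ref{sec:IFT}, proves Theorem \ref{thm:converse}. Two auxiliary proofs are deferred to the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Set-up}
Except in Section \ref{sec:nec}, the symbol $\cC$ stands for either ``smooth'' or ``real analytic'', and $K$ is of class $\cC$. The regular point is the origin, its inner normal is $e_n$, and $\gamma:=\gamma(e_n)$. Rescaling by a factor $r$ leaves $L_0$ unchanged and replaces $b_*$ by $r^{2s-1}b_*$. Constants depend only on $L_0$ unless stated otherwise.

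The symbol $A$ is homogeneous of degree $2s$ and smooth away from $0$. It satisfies $A(-\xi)=\overline{A(\xi)}$ and $\Ree A(\xi)\ge c|\xi|^{2s}$. Hence $|\gamma-s|<\frac12$. For $s<\frac12$ we have $A(e_n)=c_+e^{-i\pi s}+c_-e^{i\pi s}$ with $c_\pm>0$ by (K1). So in all cases
\begin{equation}\label{eq:fact}
0<\gamma<2s,\qquad A(\tau e_n)=|A(e_n)|\,(i\tau)^\gamma(-i\tau)^{2s-\gamma}\quad(\tau\in\R).
\end{equation}

Let $J$ be the inverse Fourier transform of $A(\xi)/|\xi|^2$. It is homogeneous of degree $2-2s-n$ and solves $\Delta J(x)=K(-x)$ for $x\neq0$. Therefore $J$ is locally integrable and of class $\cC$ away from $0$. For $w,\phi\in C_c^1(\R^n)$,
\begin{equation}\label{eq:J}
\langle L_0w,\phi\rangle=\iint J(x-y)\,\nabla w(y)\cdot\nabla\phi(x)\,dx\,dy .
\end{equation}

The following reduction is proved in the Appendix.

\begin{lem}[Localization]\label{lem:loc}
Assume that $\varphi$ is of class $\cC$ near $0$, and let $\eps>0$. There are $\zeta\in C_c^\infty(\R^n)$ with $\zeta=1$ near $0$, and $g\in C^1(\R^{n-1})$ with $g(0)=0$ and $\|\nabla g\|_\infty\le\eps$, such that the following holds. The function $\zeta u$ belongs to $C_c^1\cap H^{1+s}(\R^n)$ and vanishes in $\{x_n\le g(x')\}$. Near $0$ we have $\Omega_u=\{x_n>g(x')\}$, and $L(\zeta u)=f$ in $\Omega_u$, where $f$ is of class $\cC$ in a full neighborhood of $0$.
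\end{lem}

\subsection{Notation and function spaces}
We write $x=(x',x_n)$, $\R^n_+=\{x_n>0\}$, $B_r^+=B_r\cap\R^n_+$ and $B_r'=B_r\cap\{x_n=0\}$. Functions may be complex valued, and pairings are bilinear. Fix $\beta>0$ with
\[
4\beta<\min\{2s-\gamma,\ \tfrac12+s-\gamma\},\qquad\text{and set}\quad\kappa:=\gamma+4\beta,\quad p(x):=(x_n)_+^\gamma .
\]
\begin{itemize}
\item $\tH$ is the space of functions in $H^s(\R^n)$ supported in $\overline{B_1^+}$. It is the closure of $C_c^\infty(B_1^+)$. Equations ``in $B_1^+$'' are understood in the dual space $\tH'$.
\item $X$ is the space of $w\in H^s_{loc}(\R^n)$ which vanish in $\{x_n<0\}$ and satisfy
\[
\|w\|_X:=\sup_{R\ge1}R^{-\kappa}\|w(R\,\cdot)\|_{H^s(B_1)}<\infty .
\]
We have $\tH\subset X$ and $p\in X$. Since $\kappa<2s$, the operator $L_0:X\to\tH'$ is bounded.
\item For $z\in\{x_n=0\}$ and $r>0$ let $S_{z,r}w:=r^{-\gamma}w(z+r\,\cdot)$. Note that $S_{z,r}p=p$.
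\item $\ell(w):=\int_{B_1}wp\big/\int_{B_1}p^2$, and $\ex(w):=\|w-\ell(w)p\|_X$. For all $c\in\mathbb C$ we have $\ex(w)\le C\|w-cp\|_X$.
\item $\cE$ is the complex Banach space of bilinear forms $E$ on $X\times\tH$ such that
\[
|E(w,\phi)|\le\|E\|\,r^{n-2s}\,\|w(z+r\,\cdot)\|_X\,\|\phi(z+r\,\cdot)\|_{H^s}
\]
whenever $z_n=0$, $B_r(z)\subset B_1$ and $\phi$ is supported in $\overline{B_r(z)}$. Here $\|E\|$ is the best constant. We regard $E$ as an operator $X\to\tH'$.
\end{itemize}

By the Lax--Milgram lemma, $L_0:\tH\to\tH'$ is invertible. So if $\|E\|$ is small, then for $F\in L^\infty(B_1)$ and $U\in X$ there is a unique solution
\[
w=\mathcal D(E,F,U)\in U+\tH\qquad\text{of}\qquad(L_0+E)w=F\ \text{ in }B_1^+ .
\]
By the Neumann series, $\mathcal D$ is holomorphic with values in $X$. It is linear in $(F,U)$, and $\|w\|_X\le C(\|F\|_\infty+\|U\|_X)$.

\section{Asymptotics}\label{sec:asymp}
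We first record the boundary expansion for the model operator and turn it into a recursion between consecutive scales (Lemma \ref{lem:rec}). From this we derive the boundary Harnack principle (Proposition \ref{prop:BH}).

\subsection{The half-space problem}
Expansions of the following kind are well known (cf.\ \cite{Gru,DRSV}). The version which we need is proved in the Appendix.

\begin{prop}\label{prop:model}
We have $L_0p=0$ in $\R^n_+$. If $w\in X$ and $L_0w=0$ in $B_1^+$, then there is $c\in\mathbb C$ such that
\[
\|S_{0,r}(w-cp)\|_X\le Cr^{4\beta}\|w\|_X\qquad\text{for }0<r\le1 .
\]
\end{prop}

\begin{lem}[Iteration]\label{lem:rec}
There are $\theta\in(0,\frac12)$ with $\theta^\beta\le\frac14$, and constants $C_1,C_2\ge1$, with the following property. Let $\|E\|$ be small, and let $w\in X$ solve $(L_0+E)w=F\in L^\infty$ in $B_1^+$. For $z\in\overline{B'_{1/2}}$ and $r_j:=\theta^j/2$ put
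\[
\ell_j(w):=\ell(S_{z,r_j}w),\qquad[w]_j:=\ex(S_{z,r_j}w)+C_1r_j^{4\beta}\|F\|_\infty .
\]
Then for all $j\ge0$,
\begin{equation}\label{eq:rec}
[w]_{j+1}\le\tfrac12\theta^{3\beta}[w]_j+C_2\|E\|\,|\ell_j(w)|,\qquad|\ell_{j+1}(w)-\ell_j(w)|\le C_2[w]_j .
\end{equation}
\end{lem}

\begin{proof}
Let $w_j=S_{z,r_j}w$. By scaling, the definition of $\|E\|$, and $2s-\gamma>4\beta$,
\[
\|L_0w_j\|_{\tH'}\le\|E\|\,\|w_j\|_X+Cr_j^{4\beta}\|F\|_\infty=:\varrho .
\]
Let $w'\in\tH$ solve $L_0w'=L_0w_j$ in $B_1^+$, so that $\|w'\|_X\le C\varrho$. Applying Proposition \ref{prop:model} to $w_j-\ell_j(w)p-w'$ gives
\[
\ex(w_{j+1})\le C\theta^{4\beta}\ex(w_j)+C_\theta\varrho .
\]
Fix $\theta$ with $C\theta^\beta\le\frac14$, and use $\|w_j\|_X\le C|\ell_j(w)|+\ex(w_j)$. The first inequality in \eqref{eq:rec} follows if $C_1$ is large and $\|E\|$ is small, depending on $\theta$. The second one holds because $\ell_{j+1}(w)-\ell_j(w)=\ell\big(S_{0,\theta}(w_j-\ell_j(w)p)\big)$.
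\end{proof}

For fixed $E$, the quantity $[\,\cdot\,]_j$ is a seminorm on the space of such solutions.

\subsection{A boundary Harnack principle for complex operators}

\begin{prop}\label{prop:BH}
There is $\delta>0$ with the following property. Let $E\in\cE$, $F,\tilde F\in L^\infty(B_1)$ and $U,\tilde U\in X$, and assume that
\begin{equation}\label{eq:small}
\|E\|+\|F\|_\infty+\|U-p\|_X<\delta .
\end{equation}
Put $V=\mathcal D(E,F,U)$, $W=\mathcal D(E,\tilde F,\tilde U)$ and $m=\|\tilde F\|_\infty+\|\tilde U\|_X$. Then there is a function $q=Q(E,F,U;\tilde F,\tilde U)\in C^\beta(\overline{B'_{1/2}})$ with these properties.
\begin{itemize}
\item[(i)] For all $z\in\overline{B'_{1/2}}$ and $j\ge0$,
\begin{gather*}
|\ell_j(V)|\ge cr_j^\beta,\qquad\|S_{z,r_j}V\|_X\le C|\ell_j(V)|,\\
\|S_{z,r_j}(W-q(z)V)\|_X\le Cm\,r_j^{3\beta}.
\end{gather*}
\item[(ii)] $\|q\|_{C^\beta}\le Cm$.
\item[(iii)] $Q$ is holomorphic with values in $C^\beta(\overline{B'_{1/2}})$, linear in $(\tilde F,\tilde U)$, and real for real data.
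\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: The denominator.} The function $V-U\in\tH$ solves $(L_0+E)(V-U)=F-L_0(U-p)-EU$. Hence $\|V-p\|_X\le C\delta$, and $|\ell_0(V)-1|+[V]_0\le C\delta$ for every $z$. Fix $C_3\ge4C_2$ with $[V]_0\le C_3\delta|\ell_0(V)|$. If $[V]_j\le C_3\delta|\ell_j(V)|$, then \eqref{eq:rec} gives
\[
|\ell_{j+1}(V)|\ge(1-C_2C_3\delta)|\ell_j(V)|,\qquad[V]_{j+1}\le\tfrac34C_3\delta|\ell_j(V)| .
\]
For small $\delta$ we conclude by induction that
\begin{equation}\label{eq:cone}
[V]_j\le C_3\delta|\ell_j(V)|,\qquad|\ell_{j+1}(V)|\ge\theta^\beta|\ell_j(V)|\qquad\text{for all }j .
\end{equation}
This proves the first two inequalities in (i).

\emph{Step 2: The quotient.} Let $q_j=\ell_j(W)/\ell_j(V)$ and $Z_j=W-q_jV$. Then $\ell_j(Z_j)=0$, so \eqref{eq:rec} yields
\[
[Z_j]_{j+1}\le\tfrac12\theta^{3\beta}[Z_j]_j,\qquad|q_{j+1}-q_j|=\frac{|\ell_{j+1}(Z_j)|}{|\ell_{j+1}(V)|}\le\frac{C_2[Z_j]_j}{|\ell_{j+1}(V)|}.
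\]
With \eqref{eq:cone} we obtain, for small $\delta$,
\[
[Z_{j+1}]_{j+1}\le[Z_j]_{j+1}+|q_{j+1}-q_j|\,[V]_{j+1}\le\big(\tfrac12\theta^{3\beta}+C_2C_3\delta\big)[Z_j]_j\le\theta^{3\beta}[Z_j]_j .
\]
Since $|q_0|+[Z_0]_0\le Cm$, it follows that $[Z_j]_j\le Cmr_j^{3\beta}$. By \eqref{eq:cone}, the sequence $r_j^{3\beta}/|\ell_j(V)|$ decreases at least by the factor $\theta^{2\beta}$ in each step. Hence $q_j$ has a limit $q(z)$, and
\[
|q(z)-q_j|\le Cm\,r_j^{3\beta}/|\ell_j(V)|\le Cm\,r_j^{2\beta}.
\]
This gives $|q(z)|\le Cm$ and the last inequality in (i).

\emph{Step 3: H\"older continuity and holomorphy.} Let $r_{j+1}<|z-z'|\le r_j$, and let $\ell_j$ be centered at $z$. Since $B_{r_j}(z)\subset B_{2r_j}(z')$, we may use (i) at both points:
\[
|q(z)-q(z')|\,|\ell_j(V)|\le|\ell_j(W-q(z)V)|+|\ell_j(W-q(z')V)|\le Cm\,r_j^{3\beta}.
\]
So $|q(z)-q(z')|\le Cm|z-z'|^{2\beta}$, which proves (ii).

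For fixed $z$, each $q_j$ is a holomorphic function of the data, linear in $(\tilde F,\tilde U)$ and real for real data. The convergence $q_j\to q(z)$ is locally uniform in the data, so $q(z)$ has the same properties. Finally, a locally bounded map into $C^\beta$ whose point evaluations are holomorphic is itself holomorphic, by Cauchy's formula.
\end{proof}

\section{Mapping Properties}\label{sec:map}
In this section we show that a $C^1$ change of variables turns $L$ into an operator $L_0+E$, and that $E$ depends on the change of variables as regularly as $K$ allows. We consider maps $\Phi\in C^1(\R^n;\R^n)$ with $\|D\Phi-I\|_\infty<\frac12$. Modulo constants, they form a ball in the affine Banach space with distance $\|D\Phi_1-D\Phi_2\|_\infty$.

\begin{prop}\label{prop:map}
Let $|b_*|\le1$. There is a map $\Phi\mapsto E_\Phi\in\cE$ of class $\cC$ with
\[
\|E_\Phi\|\le C(\|D\Phi-I\|_\infty+|b_*|),\qquad\|D_\Phi E_\Phi\|\le C,
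\]
such that for compactly supported $w,\phi\in H^s(\R^n)$ with $w\circ\Phi\in X$ and $\phi\circ\Phi\in\tH$,
\begin{equation}\label{eq:pull}
\langle Lw,\phi\rangle=\langle(L_0+E_\Phi)(w\circ\Phi),\phi\circ\Phi\rangle .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: A multilinear estimate.} Let $\mathcal K$ be the space of $C^1$ kernels $k(x,y)$ on $\{x\ne y\}$ with continuous mixed derivatives $\nabla_x\nabla_yk$ and finite norm
\[
\|k\|=\sup|x-y|^{n+2s-2}\big(|k|+|x-y||\nabla_{x,y}k|+|x-y|^2|\nabla_x\nabla_yk|\big).
\]
Let $\mathcal M$ be the space of bounded continuous matrix fields whose rows are divergence free. Take $k\in\mathcal K$ and $M,\tilde M\in\mathcal M$, each of norm one. Choose $\eta\in C_c^\infty((\frac12,1))$ with $\int\eta(t)\frac{dt}t=1$, and set
\[
B_t(w,\phi)=\iint k(x,y)\,\eta\big(\tfrac{|x-y|}t\big)\,(M\nabla w)(y)\cdot(\tilde M\nabla\phi)(x)\,dx\,dy,\qquad B=\int_0^\infty B_t\frac{dt}t .
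\]
Since $M\nabla w=\operatorname{div}(wM)$, either gradient can be moved onto the kernel. Moving both defines $B_t$ for $w,\phi\in L^2$. Schur's test, applied to the four resulting expressions, gives
\[
|B_t(w,\phi)|\le Ct^{-2s}|w|_t\,|\phi|_t,\qquad|w|_t:=\inf_{w=w_0+w_1}\big(\|w_0\|_{L^2}+t\|\nabla w_1\|_{L^2}\big).
\]
Splitting $w$ at frequency $1/t$ shows that $\int_0^\infty t^{-2s}|w|_t^2\frac{dt}t\le C\|w\|_{H^s}^2$. So $B$ is bounded on $H^s\times H^s$.

Now let $w\in X$ and $\phi\in\tH$. For $t\le1$ only the values of $w$ in $B_2$ enter $B_t(w,\phi)$. For $t\ge1$,
\[
|B_t(w,\phi)|\le Ct^{-n-2s}\|w\|_{L^1(B_{2t})}\|\phi\|_{L^1}\le Ct^{\kappa-2s}\|w\|_X\|\phi\|_{L^2}.
\]
Hence $|B(w,\phi)|\le C\|w\|_X\|\phi\|_{H^s}$. The norms of $\mathcal K$ and $\mathcal M$ are invariant under translations and the natural dilations. Therefore $(k,M,\tilde M)\mapsto B$ is a bounded trilinear map into $\cE$.

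\emph{Step 2: Dependence on $\Phi$.} Let $B_\Phi$ be the form with
\[
k(x,y)=J(\Phi(x)-\Phi(y)),\qquad M=\tilde M=\cof D\Phi=(\det D\Phi)D\Phi^{-T}.
\]
By Piola's identity $M\in\mathcal M$, and $M$ is a polynomial in $D\Phi$. The function $d(x,y)=(\Phi(x)-\Phi(y))/|x-y|$ is affine in $\Phi$ and takes values in $\{\frac12\le|d|\le\frac32\}$. Up to sign, the weighted quantities in $\|k\|$ are
\[
J(d),\quad D\Phi(x)^T\nabla J(d),\quad D\Phi(y)^T\nabla J(d),\quad D\Phi(x)^TD^2J(d)D\Phi(y).
\]
Composition with a function of class $\cC$ near a compact set is a map of class $\cC$ with respect to the supremum norm. So $\Phi\mapsto B_\Phi\in\cE$ is of class $\cC$, with bounded derivative.

\emph{Step 3: The drift.} Let $s>\frac12$. The form $\int(b_*\cdot M\nabla w)\phi$ is bounded by $C|b_*|\|M\|_\infty$ on $H^1\times L^2$ and on $L^2\times H^1$. By interpolation it is bounded on $H^s\times H^{1-s}$, and so on $H^s\times H^s$. It is local and scales like $r^{n-1}\le r^{n-2s}$ for $r\le1$. Thus it lies in $\cE$, with norm at most $C|b_*|\|M\|_\infty$.

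Define $E_\Phi$ as $B_\Phi-B_{\mathrm{id}}$ plus this form with $M=\cof D\Phi$. We have $(\det D\Phi)(\nabla w)\circ\Phi=M\nabla(w\circ\Phi)$. So for $C_c^1$ functions, \eqref{eq:pull} follows from \eqref{eq:J} by a change of variables. The general case follows by density.
\end{proof}

\section{Application of the Implicit Function Theorem}\label{sec:IFT}
We now prove Theorem \ref{thm:main}. We first pass to a scale at which $\nabla u$ is close to $pe_n$. Then we derive the fixed point equation for the translates of the free boundary. We write
\[
\Psi(x)=(x',x_n+g(x')),\qquad U=(U_1,\dots,U_n)=(\nabla u)\circ\Psi .
\]

\begin{lem}[Normalization]\label{lem:norm}
Let $\eps>0$. After a cut-off, a dilation and multiplication by a non-zero constant, we may assume the following. The function $u\in C_c^1\cap H^{1+s}$ vanishes in $\{x_n\le g(x')\}$ and solves $Lu=f$ in $B_2\cap\{x_n>g(x')\}$. Here $g(0)=0$, $f$ is of class $\cC$ near $\overline{B_2}$, and
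\begin{equation}\label{eq:norm}
\|\nabla g\|_\infty+|b_*|+\|\nabla f\|_{C^1(B_2)}+\|U-pe_n\|_X\le\eps .
\end{equation}
\end{lem}

\begin{proof}
Let $R$ be large, and let $\eps'$ be small compared with $1/R$. By Lemma \ref{lem:loc} and a dilation we obtain all assertions except \eqref{eq:norm}, together with $\|\nabla g\|_\infty+|b_*|\le\eps'$. By Proposition \ref{prop:map}, $(L_0+E_\Psi)U=(\nabla f)\circ\Psi$ in $B_1^+$ and $\|E_\Psi\|\le C\eps'$. We apply Lemma \ref{lem:rec} at $z=0$ and sum over the components of $U$.

Suppose that $|\ell_j(U)|\le R([U]_j+r_j^{3\beta})$ for all large $j$. Then \eqref{eq:rec} gives $[U]_{j+1}\le\frac34\theta^{3\beta}[U]_j+r_j^{3\beta}$. So $[U]_j$ and $\ell_j(U)$ are $O(r_j^{3\beta})$, and $\fint_{B_r}|\nabla u|=O(r^{\gamma+3\beta})$. As $u$ vanishes below the graph, $\fint_{B_r}u=O(r^{1+\gamma+3\beta})$. This contradicts Definition \ref{defi:reg}.

Hence $[U]_j+r_j^{3\beta}<|\ell_j(U)|/R$ for arbitrarily large $j$. For such $j$ replace $u$ by $u(r_j\,\cdot)/(r_j^{1+\gamma}|\ell_j(U)|)$. This does not increase $\|\nabla g\|_\infty$ or $|b_*|$. The new right hand side satisfies $\|\nabla f\|_{C^1(B_2)}=O(r_j^\beta)$. Moreover, $\|U-cp\|_X\le1/R$ for a vector $c\in\R^n$ with $\sum|c_i|=1$.

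For $i<n$ we have $\p_n(U_i+\p_ig\,U_n)=\p_iU_n$, as both sides equal $\p_i\p_n(u\circ\Psi)$. Test this with a fixed $\phi\in C_c^\infty(B_1^+)$ such that $\int p\,\p_n\phi\ne0$. Since $\int p\,\p_i\phi=0$, we get $|c_i|\le C(1/R+\eps')$. After a change of sign of $u$ if necessary, \eqref{eq:norm} holds for large $R$ and $j$.
\end{proof}

Fix $\chi\in C_c^\infty(B_{1/4})$ with $\chi=1$ near $0$, and $\chi_1\in C_c^\infty(B_{1/2})$ with $\chi_1=1$ on $B_{1/4}$. For small $a\in\R^{n-1}$ and $h\in C^1(\overline{B'_{1/2}})$ define
\[
\Phi_{a,h}(x):=\big(x'+a\chi(x),\ x_n+g(x')+\chi_1(x)h(x')\big),\qquad T_a(x'):=x'+a\chi(x',0).
\]
Let $E_{a,h}:=E_{\Phi_{a,h}}$ and $F_i^{a,h}:=(\p_if\circ\Phi_{a,h})\det D\Phi_{a,h}\in L^\infty(B_1)$. Set
\[
q_i[a,h]:=Q\big(E_{a,h},F_n^{a,h},U_n;\,F_i^{a,h},U_i\big),\qquad i=1,\dots,n-1 .
\]
If $\eps$ is small, then near $(a,h)=(0,0)$ the condition \eqref{eq:small} holds with $\delta/2$ in place of $\delta$. The map $(a,h)\mapsto\Phi_{a,h}$ is affine. By Propositions \ref{prop:BH} and \ref{prop:map}, the map $(a,h)\mapsto q[a,h]\in C^\beta$ is therefore of class $\cC$ near $(0,0)$.

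By Proposition \ref{prop:BH}\,(ii) and Cauchy's estimates, the derivative of $Q$ with respect to $(E,F)$ is bounded by $C\delta^{-1}(\|\tilde F\|_\infty+\|\tilde U\|_X)$. In our case this is at most $C\eps$, by \eqref{eq:norm}. Also $\|D_hE_{a,h}\|\le C$ and $\|D_hF_i^{a,h}\|\le C\eps$. Thus
\begin{equation}\label{eq:contr}
\|D_hq[0,0]\|_{C^1\to C^\beta}\le C\eps,
\end{equation}
with $C$ independent of $\eps$.

\begin{lem}\label{lem:eq}
Let $h_a:=g\circ T_a-g$. For small $a$ we have
\[
\nabla g+\nabla h_a+DT_a^T\,q[a,h_a]=0\quad\text{in }\overline{B'_{1/2}} .
\]
\end{lem}

\begin{proof}
The function $h_a$ is compactly supported in $B'_{1/4}$, and $h_a\to0$ in $C^1$ as $a\to0$. The diffeomorphism $\Phi=\Phi_{a,h_a}$ equals $\Psi$ outside $B_{1/2}$, and $\Phi(x',0)=(T_ax',g(T_ax'))$. So it maps $\R^n_+$ onto $\{x_n>g(x')\}$. It follows that $W_i:=\p_iu\circ\Phi$ lies in $U_i+\tH$. By \eqref{eq:pull},
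\[
W_i=\mathcal D(E_{a,h_a},F_i^{a,h_a},U_i),\qquad i=1,\dots,n .
\]

Fix $z\in\overline{B'_{1/2}}$ and write $q=q[a,h_a](z)$. By Proposition \ref{prop:BH}\,(i) and Rellich's theorem, a subsequence of $S_{z,r_j}W_n/\ell_j(W_n)$ converges in $L^2_{loc}(\R^n)$ to some $w$. This limit vanishes in $\{x_n<0\}$ and has $\ell(w)=1$. Along the same subsequence $S_{z,r_j}W_i/\ell_j(W_n)\to q_iw$.

Since $\nabla(u\circ\Phi)=D\Phi^TW$, the field $w\,\mathbf n$ with $\mathbf n=D\Phi(z)^T(q,1)\neq0$ is a limit of gradients, and so it is curl free. This means that $w$ is constant in all directions orthogonal to $\mathbf n$. As $w\not\equiv0$ vanishes in $\{x_n<0\}$, the vector $\mathbf n$ is parallel to $e_n$. The vanishing of its first $n-1$ components is the claimed identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a vector field $\mathbf v$ on $\overline{B'_{1/2}}$ let
\[
\mathcal I\mathbf v(x'):=\frac1{|\mathbb S^{n-2}|}\int_{\R^{n-1}}\frac{(x'-y')\cdot\mathbf v(y')}{|x'-y'|^{n-1}}\,\chi_1(y',0)\,dy' .
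\]
By the Schauder estimate for the Newtonian potential, $\mathcal I:C^\beta\to C^1(\overline{B'_{1/2}})$ is bounded. Moreover $\mathcal I\nabla h=h$ for $h\in C_c^1(B'_{1/4})$.

Lemma \ref{lem:eq} with $a=0$ gives $\nabla g=-q[0,0]$. So for all small $a$,
\[
h_a=\mathcal T(a,h_a),\qquad\mathcal T(a,h):=\mathcal I\big(q[0,0]-DT_a^T\,q[a,h]\big).
\]
The map $\mathcal T$ is of class $\cC$ near $(0,0)$, with values in $C^1(\overline{B'_{1/2}})$, and $\mathcal T(0,0)=0$. By \eqref{eq:contr} we may fix $\eps$ so that $\|D_h\mathcal T(0,0)\|\le\frac12$. By the smooth or analytic implicit function theorem \cite{Dei}, the equation $h=\mathcal T(a,h)$ has for small $a$ a unique small solution, and this solution is of class $\cC$ in $a$. Since $h_a\to0$ in $C^1$, it equals $h_a$. Hence $a\mapsto h_a(0)=g(a)$ is of class $\cC$ near $0$.
\end{proof}

\section{Necessity of the Kernel Regularity}\label{sec:nec}
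In this section $K$ is as in Theorem \ref{thm:converse}, and constants may depend on $L$. We construct a stable family of solutions (Lemma \ref{lem:family}) and a sequence of oscillating potentials (Lemma \ref{lem:osc}). Then we estimate how the free boundary responds to them (Proposition \ref{prop:resp}).

\subsection{Known results and barriers}
We use the following facts.
\begin{itemize}
\item[(R1)] (\cite[Theorem 1.3]{RW}, see also \cite{CRS,FRS}.) Let $\phi\in C_c^3(\R^n)$. Let $v$ be the solution of $\min\{Lv,v-\phi\}=0$ in $\R^n$ which vanishes at infinity, and let $u=v-\phi$. Then $\|v\|_{C^{1,s}}\le C\|\phi\|_{C^3}$. There is $\alpha>0$ such that for each free boundary point $y$ there are $c_y\ge0$ and $\nu_y\in\Sp$ with
\[
\big|u(x)-c_y((x-y)\cdot\nu_y)_+^{1+s}\big|\le C\|\phi\|_{C^3}|x-y|^{1+s+\alpha}\quad\text{in }B_1(y).
\]
If $c_y>0$, then $y$ is a regular point, with normal $\nu_y$.
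\item[(R2)] The fundamental solution $G$, given by $\hat G=1/A$, satisfies $0\le G\le C|x|^{2s-n}$. This follows by integrating the heat kernel bounds of \cite{CK} in time.
\item[(R3)] A homogeneous distribution is smooth (analytic) away from $0$ if and only if its Fourier transform is \cite[Theorems 8.1.8 and 8.4.18]{Hor}. Hence $G$ is smooth (analytic) away from $0$ if and only if $K$ is.
\item[(R4)] (The FBI criterion, \cite{Del}, \cite[Chapter V]{BCH}.) For $N\ge1$ and $\xi\in\Sp$ let
\[
a_{N,\xi}(x):=\int G(y)\,e^{-iN\xi\cdot y-N(x-y)^2}\,dy .
\]
If $a_{N,\xi}(x)=O(e^{-cN})$ for some $c>0$, uniformly in $\xi$ and in $x$ near $x_0$, then $G$ is analytic near $x_0$. If it is $O(N^{-j})$ for all $j$, then $G$ is smooth near $x_0$.
\end{itemize}
By the maximum principle, the solution in (R1) is the least non-negative supersolution above $\phi$. In particular, the map $\phi\mapsto v$ is a contraction in the supremum norm. By interpolation, (R1) also gives
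\begin{equation}\label{eq:grad}
r^{-s}\nabla u(y+rx)=(1+s)c_y(x\cdot\nu_y)_+^s\,\nu_y+o(1)(1+|x|^{3s/2})\quad\text{as }r\to0,
\end{equation}
uniformly in $x\in\R^n$ and in the free boundary point $y$.

The next lemma contains two standard barrier arguments (cf.\ \cite{CRS,FR24}).

\begin{lem}\label{lem:bar}
Let $Y,Z\in C^{1,s}(\R^n)$ be bounded.
\begin{itemize}
\item[(i)] Let $Y\ge0$, let $LY\ge0$ in $B_1(x_0)$, and let $Y\ge1$ on a ball $B$ with positive distance from $B_1(x_0)$. Then $Y\ge c(1-|x-x_0|^2)_+^s$. The constant $c>0$ depends only on the radius of $B$ and on an upper bound for its distance from $x_0$.
\item[(ii)] There is $\eta>0$ such that the following holds for all $\mu>0$ and $\nu\in\Sp$. If $Z\ge\mu(x\cdot\nu)_+^s-\eta\mu(1+|x|^{3s/2})$ in $\R^n$ and $LZ\ge-\eta\mu$ in $\{Z<0\}$, then $Z\ge0$ in $B_1$.
\end{itemize}
\end{lem}

\begin{proof}
(i) In $B_1(x_0)$, the function $L(1-|x-x_0|^2)_+^s$ is constant, by the one-dimensional case applied on each line. Also $L\mathbf 1_B\le-c'<0$ there. So we may compare $Y$ with $c(1-|x-x_0|^2)_+^s+\mathbf 1_B$.

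(ii) We may take $\mu=1$. Let $t=\eta(1+2^{3s/2})$, so that $Z\ge-t$ on $\overline{B_2}$. Let $\phi\in C_c^\infty(B_{3/2})$ with $0\le\phi\le1$ and $\phi=1$ on $B_1$. Suppose that $Z<0$ somewhere in $B_1$. Then the minimum of $Z-t\phi$ over $\overline{B_2}$ is less than $-t$, and it is attained at a point $x_1\in B_{3/2}$ with $Z(x_1)<0$. Hence
\[
-C\eta\le L(Z-t\phi)(x_1)\le-\int_{\R^n\setminus B_2}Z(y)K(y-x_1)\,dy\le-c+C\eta ,
\]
which is false for small $\eta$.
\end{proof}

\subsection{A family of solutions}
Let $P=1-|x|^2$. Fix $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$. For $\|\omega\|_{C^3(\R^n)}\le\eps_0\le1$, let $v[\omega]$ be the solution with obstacle $\chi(P+\omega)$, and let $u[\omega]=v[\omega]-\chi(P+\omega)$. Since $v[\omega]>0$, its contact set lies in $B_{3/2}$.

\begin{lem}\label{lem:family}
If $\eps_0$ is small, there is $c_0>0$ such that $c_y\ge c_0$ and $\nu_y\cdot y\ge c_0$ at all free boundary points of $u[\omega]$. The contact set is
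\[
\{r\vartheta:\ \vartheta\in\Sp,\ 0\le r\le\rho[\omega](\vartheta)\}
\]
for a positive function $\rho[\omega]\in C^1(\Sp)$. The map $\omega\mapsto\rho[\omega]$ is continuous in the supremum norms.
\end{lem}

\begin{proof}
\emph{Step 1: The case $\omega=0$.} Let $v=v[0]$ and $\bar u=v-P$, and let $\Lambda$ be the contact set. For $h\in\R^n$ and $t>1$, the functions
\[
\tfrac12\big(v(x+h)+v(x-h)\big)+|h|^2\qquad\text{and}\qquad v_t(x):=t^{-2}v(tx)+1-t^{-2}
\]
are non-negative supersolutions above $P$. So they lie above $v$. The first inequality (the semiconvexity argument of \cite{Sil}) shows that $\bar u$ is convex. Hence $\Lambda$ is convex. It is symmetric, and it has interior points, since otherwise $Lv\equiv0$. Thus $0$ is an interior point.

If $x$ is an interior point of $\Lambda$, then $v_t-v$ has a zero minimum at $x$ for $t$ close to $1$. Therefore $Lv(x)>Lv_t(x)\ge0$.

The functions $(v_t-v)/(t-1)\ge0$ are supersolutions outside $\Lambda$. As $t\to1$ they converge locally uniformly to $Y=x\cdot\nabla\bar u-2\bar u$. This limit is positive somewhere outside $B_5$, because $t^{-2}\bar u(tx)\to|x|^2>\bar u(x)$ as $t\to\infty$ if $|x|$ is large. Let $y\in\p\Lambda$, and let $\nu$ be the outer normal of a supporting plane at $y$. Lemma \ref{lem:bar}\,(i) in $B_1(y+\nu)$ gives $Y(y+r\nu)\ge cr^s$ for $0<r<1$. By \eqref{eq:grad} we conclude that $c_y>0$. By convexity, $\nu_y\cdot y>0$.

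\emph{Step 2: Perturbation.} Let $\omega_k\to\omega$ uniformly, with $\|\omega_k\|_{C^3}\le1$. Then $v[\omega_k]\to v[\omega]$ uniformly, and the $C^{1,s}$ bound gives $Lv[\omega_k]\to Lv[\omega]$ uniformly. Let $y_k\to y$, where $y_k$ is a free boundary point of $u[\omega_k]$. The expansions in (R1) pass to the limit. So $y$ is a free boundary point of $u[\omega]$ if $\liminf c_{y_k}>0$, and $c_{y_k}\nu_{y_k}\to c_y\nu_y$ whenever $y$ is a free boundary point.

If $\omega=0$, then $y$ is always a free boundary point, by Step 1 and because $u[0](y)=Lv[0](y)=0$. By compactness we obtain the bounds on $c_y$ and $\nu_y\cdot y$ for small $\eps_0$, as well as $Lv[\omega](0)>0$. So each ray from the origin starts in the contact set, and it leaves this set transversally at every free boundary point which it meets. It therefore meets exactly one. The continuity of $\rho$ follows from the convergence statement above.
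\end{proof}

\subsection{Oscillating potentials}

\begin{lem}\label{lem:osc}
Suppose that $K$ is not analytic. There are unit vectors $e\ne\pm\xi$, numbers $N_k\to\infty$, $\log N_k\le\lambda_k=o(N_k)$ and $m_k\ge e^{-C\lambda_k}$, and real functions $h_k\in C_c^\infty(\{x\cdot e<-8\})$, such that $\omega_k:=G*h_k$ satisfies the following.
\begin{itemize}
\item[(i)] $\||x|^{n+1}h_k\|_{C^3}+\|\omega_k\|_{C^3}\le N_k^{-4}$.
\item[(ii)] In $\{x\cdot e\ge-2/N_k\}$ we have $|\omega_k|\le(1+o(1))m_k$, and $|\nabla^j\omega_k|\le Cm_kN_k^j$ for $j\le3$.
\item[(iii)] $\omega_k(x/N_k)/m_k\to\cos(\xi\cdot x)$ locally uniformly.
\end{itemize}
If $K$ is not smooth, we can take $\lambda_k=O(\log N_k)$.
\end{lem}

\begin{proof}
By (R3) and homogeneity, $G$ fails to be analytic (or smooth) near some $x_0$ with $|x_0|=40$. By (R4) there are $x_k\in B_1(x_0)$, $\xi_k\to\xi$, and $N_k,\lambda_k$ as in the statement, with $|a_{N_k,\xi_k}(x_k)|\ge e^{-\lambda_k}$. Choose $e\ne\pm\xi$ with $x_0\cdot e\ge20$. We omit the index $k$ in $N$, $\lambda$ and $a=a_{N_k,\xi_k}$.

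The function $a$ is entire, and by (R2)
\[
|a(x+iy)|\le Ce^{N|y|^2}(1+|x|)^{2s-n}.
\]
Let $\tilde a(x)=a(x)\exp(C_0\lambda\arctan(x\cdot e))$, where $C_0(\arctan19-\arctan10)=2$. Let $y_k$ be a maximum point of $|\tilde a|$ on $\R^n$. Comparing with the value at $x_k$, we find for large $k$ that
\[
y_k\cdot e\ge10,\qquad|a(y_k)|\ge e^{-C\lambda},\qquad|y_k|\le e^{C\lambda}.
\]
For $|y|\le\sqrt{\lambda/N}$ we have $|\tilde a(x+iy)|\le e^{C\lambda}|\tilde a(y_k)|$. The three lines theorem, applied on the complex line through $x$ in the direction $y$, improves this to
\[
|\tilde a(x+iy)|\le e^{C\sqrt{\lambda N}\,|y|}\,|\tilde a(y_k)| .
\]
Now $\arctan$ is increasing on $\R$ and Lipschitz in $\{|\Imm t|\le\frac12\}$, and $\lambda=o(N)$. So for every fixed $T$,
\[
\big|a\big(y_k+\tfrac{x+iy}N\big)\big|\le(1+o(1))|a(y_k)|\qquad\text{for }x\cdot e\ge-T,\ |y|\le T .
\]
By Montel's and Liouville's theorems, $a(y_k+\cdot/N)/a(y_k)\to1$ locally uniformly.

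Let $\sigma_k=|a(y_k)|/a(y_k)$ and $h(x)=\Ree\big(\sigma_ke^{iN\xi_k\cdot x-N|x+y_k|^2}\big)$. Then
\[
G*h(x)=\Ree\big(\sigma_ke^{iN\xi_k\cdot x}a(x+y_k)\big).
\]
By the above and Cauchy's estimates, this function satisfies (ii) and (iii) with $m_k=|a(y_k)|$. Multiply $h$ by a cut-off function supported in $B_1(-y_k)$ and equal to one on $B_{1/2}(-y_k)$. This changes $G*h$ by $O(e^{-N/8})=o(m_k)$ in $C^3$. Finally, multiply $h$ and $m_k$ by $e^{-C'\lambda}$ with a large constant $C'$. Since $|y_k|\le e^{C\lambda}$ and $\lambda\ge\log N$, this gives (i).
\end{proof}

\subsection{The response of the free boundary}

\begin{prop}\label{prop:resp}
Let $\|\omega\|_{C^3}\le\eps_0/2$, and let $z$ be a point of the contact set of $u[\omega]$ which minimizes $x\cdot e$. With the notation of Lemma \ref{lem:osc}, put
\[
\tau_k=m_kN_k^s,\qquad d_k=\rho[\omega+\omega_k(\cdot-z)]-\rho[\omega].
\]
Then there are $c,C>0$ such that $\|d_k\|_\infty\le C\tau_k$ and $\Lip(d_k)\ge cN_k\tau_k$ for large $k$.
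\end{prop}

\begin{proof}
We omit the index $k$ in $N,m,\tau$. Write $u=u[\omega]$ and $v=v[\omega]$, and let $\Gamma$ be the free boundary of $u$. Note that $z\in\Gamma$, $\nu_z=-e$ and $m\le2N^{-4}$.

\emph{Step 1: Truncation.} Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=1$ on $[-1,\infty)$ and $\zeta=0$ on $(-\infty,-2]$. Put $\tilde\omega_k(x)=\zeta(N(x-z)\cdot e)\,\omega_k(x-z)$. Then
\[
m':=\|\tilde\omega_k\|_\infty=(1+o(1))m,\qquad|\nabla^j\tilde\omega_k|\le CmN^j\quad(j\le3).
\]
The obstacles belonging to $\omega+\omega_k(\cdot-z)$ and $\omega+\tilde\omega_k$ differ only at points of $B_3$ with distance at least $1/N$ from $\{u=0\}$. At such points $u\ge cN^{-1-s}$ by (R1), whereas obstacles and solutions are perturbed by at most $N^{-4}$. So each of the two solutions lies above both obstacles, and by minimality they coincide.

Write $v_k=v[\omega+\tilde\omega_k]$ and $u_k=u[\omega+\tilde\omega_k]$. Then $|v_k-v|\le m'$ and $|u_k-u|\le2m'$. We have $Lu\ge f:=-L(\chi(P+\omega))$, with equality in $\{u>0\}$, and $f$ is Lipschitz. The corresponding right hand side $f_k$ of $u_k$ satisfies $|f_k-f|\le CmN^{2s}$.

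\emph{Step 2: Sliding.} For $y\in\Gamma$ and fixed $\sigma\in(0,1]$ and $t\in\R$ let
\[
Z(x)=\frac{u_k(y+\sigma x/N)-u(y+\sigma x/N+t\tau\nu_y)}{m\sigma^s}.
\]
Since $\tau N\to0$, it follows from \eqref{eq:grad} that, uniformly in $y$ as $k\to\infty$,
\begin{equation}\label{eq:Z}
Z(x)=\frac{(u_k-u)(y+\sigma x/N)}{m\sigma^s}-t(1+s)c_y(x\cdot\nu_y)_+^s+o(1)(1+|x|^{3s/2}).
\end{equation}
Where $Z<0$, the translate of $u$ is positive. Where $Z>0$, the function $u_k$ is positive. Hence
\begin{equation}\label{eq:LZ}
L(\pm Z)\ge-C\sigma^s-o(1)\quad\text{in }\{\pm Z<0\},
\end{equation}
with $C$ independent of $\sigma$ and $t$.

Take $\sigma=1$ and $t=\mp T$ with a large constant $T$. Then Lemma \ref{lem:bar}\,(ii) applies to $\pm Z$ and gives
\[
u(\cdot-T\tau\nu_y)\le u_k\le u(\cdot+T\tau\nu_y)\quad\text{in }B_{1/N}(y).
\]
Since $\nu_y\cdot y\ge c_0$, this implies $\|d_k\|_\infty\le C\tau$. In particular, after the rescaling $x\mapsto z+x/N$, both contact sets converge locally to the half-space $\{x\cdot e\ge0\}$.

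\emph{Step 3: The lower bound.} The function
\[
Y_k(x)=m^{-1}\big(m'-(v_k-v)(z+x/N)\big)
\]
is non-negative. It is a supersolution where $u_k>0$, and hence in a ball $B_1((1+o(1))\nu_z)$. On the common contact set we have $v_k-v=\tilde\omega_k$. So by Lemma \ref{lem:osc}\,(iii), $Y_k\ge\frac12$ on a fixed ball in $\{x\cdot e>1\}$ on which $\cos(\xi\cdot x)\le0$. By Lemma \ref{lem:bar}\,(i),
\[
Y_k\ge c(2x\cdot\nu_z-|x|^2)_+^s-o(1).
\]
In $B_1$ we have $m^{-1}(u-u_k)(z+x/N)=Y_k(x)-(1-\cos(\xi\cdot x))+o(1)$. Outside $B_1$ we use $|u-u_k|\le2m'$. Together these give
\begin{equation}\label{eq:low}
m^{-1}(u-u_k)(z+x/N)\ge c(x\cdot\nu_z)_+^s-C|x|^{3s/2}-o(1)\quad\text{in }\R^n .
\end{equation}
Insert this into \eqref{eq:Z} with $y=z$ and $t=-t_0$, where $t_0(1+s)c_z=c/2$. We obtain
\[
-Z\ge\tfrac c2(x\cdot\nu_z)_+^s-C\sigma^{s/2}|x|^{3s/2}-o(1)(1+|x|^{3s/2}).
\]
In view of \eqref{eq:LZ}, Lemma \ref{lem:bar}\,(ii) applies to $-Z$ if $\sigma$ is small and $k$ is large. Thus $u_k\le u(\cdot-t_0\tau\nu_z)$ in $B_{\sigma/N}(z)$, and so $d_k(z/|z|)\ge c\tau$.

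Since $\xi\ne\pm e$, there are points $z_k\in\Gamma$ with $N(z_k-z)\to\bar x$, where $\bar x\cdot e=0$ and $\bar x\cdot\xi=\pi$. At $z_k$ the rescaled perturbation converges to $-\cos(\xi\cdot x)$. We repeat the argument there with $m'+(v_k-v)$, which is a non-negative supersolution in $\{u>0\}$. This gives \eqref{eq:low} at $z_k$, with $u_k-u$ in place of $u-u_k$. It follows that $d_k(z_k/|z_k|)\le-c\tau$. As $|z_k-z|\le C/N$, we conclude that $\Lip(d_k)\ge cN\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Let $\mu\ge0$ be a smooth function which vanishes in $B_3$ and equals $|x|^{-n-1}$ outside $B_4$. Let $\mathcal Z$ be the open unit ball in the Banach space of $C^3$ functions on $\R^n$ with bounded derivatives of order $0$ to $3$. For $\psi\in\mathcal Z$ put
\[
\omega_\psi=-\eps\,G*(\mu(1+\psi)).
\]
By (R2), $\omega_\psi$ vanishes at infinity, and $\|\omega_\psi\|_{C^3}\le\eps_0/2$ if $\eps>0$ is small.

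\emph{Step 1: Each $\psi$ gives a solution.} Let $v=v[\omega_\psi]-\omega_\psi$ and $\varphi=\chi P+(1-\chi)v$. Then $v-\varphi=\chi(v-P)\ge0$. This function equals $u[\omega_\psi]$ in $B_2$ and vanishes outside $B_3$. Moreover $Lv=Lv[\omega_\psi]+\eps\mu(1+\psi)$ is non-negative and vanishes where $v>\varphi$. By Lemma \ref{lem:family}, it remains to find $\psi$ such that $\rho[\omega_\psi]$ is not analytic (respectively, not smooth).

\emph{Step 2: Baire's theorem.} For a function $\rho$ on $\Sp$, let $|\rho|_j$ be the supremum of its $j$-th distributional derivatives along unit speed great circles. Suppose that all $\rho[\omega_\psi]$ are analytic. Then $\mathcal Z$ is the union over $M\in\mathbb N$ of the sets
\[
\mathcal F_M=\{\psi\in\mathcal Z:\ |\rho[\omega_\psi]|_j\le M^jj!\ \text{ for all }j\ge1\},
\]
which are closed by Lemma \ref{lem:family}. So some $\mathcal F_M$ has an interior point $\psi$.

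Apply Proposition \ref{prop:resp} with $\omega=\omega_\psi$, and let $\psi_k=\psi-h_k(\cdot-z)/(\eps\mu)$. Then $\omega_{\psi_k}=\omega_\psi+\omega_k(\cdot-z)$, and $\psi_k\to\psi$ by Lemma \ref{lem:osc}\,(i). Hence $|d_k|_j\le2M^jj!$ for all $j$ if $k$ is large. Kolmogorov's inequality $|d|_1\le\frac\pi2\|d\|_\infty^{1-1/j}|d|_j^{1/j}$ and Proposition \ref{prop:resp} give
\begin{equation}\label{eq:kol}
N_k\le C\,\tau_k^{-1/j}\,|d_k|_j^{1/j}\qquad\text{for all }j\ge2,
\end{equation}
with $C$ independent of $j$ and $k$. Choose $j=\lceil\lambda_k\rceil$. As $\tau_k\ge e^{-C\lambda_k}$, we get $N_k\le CM\lambda_k=o(N_k)$, a contradiction.

If $K$ is not smooth, then $\tau_k\ge N_k^{-j/2}$ for a fixed integer $j\ge2$ which does not depend on $\psi$. Suppose that all $\rho[\omega_\psi]$ are smooth. The same argument with the sets $\{\psi:|\rho[\omega_\psi]|_j\le M\}$ and \eqref{eq:kol} gives $N_k\le C_MN_k^{1/2}$, which is again a contradiction.
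\end{proof}

\section{Appendix}
It remains to prove Lemma \ref{lem:loc} and Proposition \ref{prop:model}. Here $K$ is again of class $\cC$. We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $D'=-i\nabla_{x'}$. Distinguishing the cases $|\xi|\le2|\xi-\eta|$ and $|\xi|>2|\xi-\eta|$, one finds
\begin{equation}\label{eq:symb}
|A(\xi)-A(\eta)|\le C\langle\xi-\eta\rangle^2\langle\xi\rangle^{2s-1}.
\end{equation}
By Peetre's and Young's inequalities it follows that, for $\zeta\in C_c^\infty(\R^n)$, $m\ge0$ and $t\in\R$,
\begin{equation}\label{eq:comm}
\|\langle D'\rangle^m[L_0,\zeta]w\|_{H^{t+1-2s}}\le C_{\zeta,m,t}\|\langle D'\rangle^mw\|_{H^t}.
\end{equation}
In particular, $[L_0,\zeta]$ and $[L,\zeta]$ map $L^2$ to $H^{-s}$.

\subsection{Proof of Lemma \ref{lem:loc}}
\emph{Step 1: The right hand side.} Let $\zeta$ be any cut-off function which equals one near $0$ and is supported where Definition \ref{defi:reg}\,(i) holds. The function $\tilde\varphi=\varphi+(1-\zeta)u$ is bounded and of class $\cC$ near $0$, and $L(\zeta u)=f:=-L\tilde\varphi$ in $\Omega_u$.

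Choose cut-off functions $\eta,\eta_1$ supported where $\tilde\varphi$ is of class $\cC$, with $\eta=1$ near $0$ and $\eta_1=1$ near the support of $\eta$. For small $x$, the substitution $y\mapsto y_x:=y+\eta_1(y)x$ gives
\[
L\tilde\varphi(x)=L[\eta\,\tilde\varphi(\cdot+x)](0)-\int(1-\eta(y))\,\tilde\varphi(y_x)\,K(y_x-x)\,(1+x\cdot\nabla\eta_1(y))\,dy .
\]
The right hand side is of class $\cC$ in $x$. In the analytic case this uses that $K$ extends holomorphically to a cone $\{|\Imm y|<c|\Ree y|\}$, where it is bounded by $C|y|^{-n-2s}$.

\emph{Step 2: Sobolev regularity.} The function $w=\pm\p_i(\zeta u)$ is continuous, has compact support and vanishes outside $\Omega_u$. For some $r>0$ it solves $Lw=\pm\p_if$ in $\Omega_u\cap B_r$, with $\p_if$ smooth and bounded, so by ellipticity it is smooth there. Let $\psi_k$ be smooth convex functions which vanish on $(-\infty,1/k]$, satisfy $0\le\psi_k'\le1$, and converge to $t_+$. Then $w_k=\psi_k(w)\ge0$ is smooth in $B_r$. Since $K\ge0$, convexity gives $Lw_k\le\|\nabla f\|_\infty$ in $B_r$. For real $\eta\in C_c^\infty(B_r)$ we obtain, with constants independent of $k$,
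\[
c\|\eta w_k\|_{\dot H^s}^2\le\langle\eta Lw_k,\eta w_k\rangle+\langle[L,\eta]w_k,\eta w_k\rangle\le C+C\|\eta w_k\|_{H^s}.
\]
Letting $k\to\infty$ shows that $\nabla u$ is in $H^s$ near $0$.

Finally, we choose $\zeta$ with a smaller support, so that $\zeta u\in H^{1+s}$. The function describing $\Gamma_u$ vanishes at $0$ together with its gradient. Multiplying it by a cut-off function at a small scale, and shrinking the support of $\zeta$ once more, we obtain $g$. \qed

\subsection{Proof of Proposition \ref{prop:model}}
On functions of $x_n$, the operator $L_0$ acts by the symbol in \eqref{eq:fact}. Hence $L_0p$ is a homogeneous distribution in $x_n$ whose Fourier transform is a multiple of the locally integrable function $(-i\tau)^{2s-\gamma-1}$. Such a distribution is supported in $\{x_n\le0\}$. This is the first claim. Now let $\|w\|_X=1$ and $L_0w=0$ in $B_1^+$.

\emph{Step 1: Tangential regularity.} Let $\zeta,\tilde\zeta\in C_c^\infty(B_1)$, with $\tilde\zeta=1$ near the support of $\zeta$. Then in $\R^n_+$,
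\[
L_0(\zeta w)=R_\zeta:=[L_0,\zeta](\tilde\zeta w)-\zeta L_0((1-\tilde\zeta)w).
\]
The last term is smooth, and each of its derivatives is bounded by a multiple of $\int|w|\langle x\rangle^{-n-2s}$. If $v\in H^s$ is supported in $\overline{\R^n_+}$ and $L_0v=R$ in $\R^n_+$, then testing with $\bar v$ gives
\[
\|v\|_{H^s}\le C(\|R\|_{H^{-s}}+\|v\|_{L^2}).
\]
For $v=\zeta w$ this and \eqref{eq:comm} yield
\begin{equation}\label{eq:cacc}
\|w\|_{H^s(B_{1/2})}\le C\|w\|_{L^2(B_1)}+C\int|w|\langle x\rangle^{-n-2s}dx .
\end{equation}
Tangential multipliers commute with $L_0$ and preserve supports in $x_n$. So we may also take $v=\langle D'\rangle^m(1+\eps\langle D'\rangle)^{-m}(\zeta w)$ and let $\eps\to0$. For $m\ge s$ this gives
\[
\|\langle D'\rangle^m\zeta w\|_{H^s}\le C_m\big(1+\|\langle D'\rangle^m\tilde\zeta w\|_{L^2}\big)\le C_m\big(1+\|\langle D'\rangle^{m-s}\tilde\zeta w\|_{H^s}\big).
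\]
By induction, $\|\langle D'\rangle^m\zeta w\|_{H^s}\le C_{\zeta,m}$ for all $m$ and $\zeta$. Then \eqref{eq:comm} gives $\|\langle D'\rangle^mR_\zeta\|_{H^{1-s}}\le C_{\zeta,m}$.

\emph{Step 2: Reduction to one dimension.} Fix $\zeta$ with $\zeta=1$ on $B_{1/2}$, and let $v=\zeta w$. Put
\[
A_0(\tau)=|A(e_n)|(1+i\tau)^\gamma(1-i\tau)^{2s-\gamma}.
\]
By \eqref{eq:fact} and \eqref{eq:symb}, $|A(\xi)-A_0(\xi_n)|\le C\langle\xi'\rangle^2\langle\xi_n\rangle^{2s-1}$. So Step 1 shows that $A_0(D_n)v=R$ in $\R^n_+$, where
\[
v\in H^m(\R^{n-1};H^s(\R)),\qquad R\in H^m(\R^{n-1};H^{1-s}(\R))
\]
with bounded norms for every $m$. Let $\varrho=|A(e_n)|^{-1}(1-\p_n)^{\gamma-2s}R$. This is a Lipschitz function of $x'$ with values in $H^{1+s-\gamma}(\R)\subset C^{\beta_0}(\R)$, where $\beta_0=\frac12+s-\gamma\in(0,1)$.

Powers of $1+\p_n$ preserve supports in $\{x_n\ge0\}$, and powers of $1-\p_n$ preserve supports in $\{x_n\le0\}$. So for each $x'$, the distribution $(1+\p_n)^\gamma v\in H^{s-\gamma}(\R)$ vanishes for $x_n<0$ and equals $\varrho$ for $x_n>0$. Since $s-\gamma>-\frac12$, it has no part concentrated at $x_n=0$. Therefore, with a constant $c_\gamma$,
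\[
v(x',x_n)=c_\gamma\int_0^{x_n}t^{\gamma-1}e^{-t}\varrho(x',x_n-t)\,dt\qquad(x_n>0).
\]
With $c=c_\gamma\varrho(0)/\gamma$ we obtain $|c|\le C$ and $|w-cp|\le C|x|^{\gamma+\beta_0}$ in $B_{1/2}$.

\emph{Step 3: Conclusion.} As $\gamma<\kappa<\gamma+\beta_0$, we now have $\|(w-cp)(r\,\cdot)\|_{L^2(B_1)}\le Cr^\kappa$ for all $r>0$. For $r\le\frac12$ apply \eqref{eq:cacc} to $(w-cp)(2r\,\cdot)$. Since $\kappa<2s$, this gives $\|(w-cp)(r\,\cdot)\|_{H^s(B_1)}\le Cr^\kappa$. For $r\ge\frac12$ the same bound follows from $\|w-cp\|_X\le C$. This is the claim, because $\kappa-\gamma=4\beta$. \qed

\end{document}
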